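\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb,enumerate}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\Hs}{\mathcal H}
\newcommand{\Ks}{\mathcal K}
\newcommand{\Fs}{\mathcal F}
\newcommand{\Ps}{\mathcal P}
\newcommand{\B}{\mathcal B}
\newcommand{\Z}{\mathcal Z}
\newcommand{\Mat}{\mathbb M}
\newcommand{\E}{\mathbb E}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\cb}{\mathit{cb}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\tr}{\mathrm{tr}}
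\newcommand{\row}{\mathrm{row}}
\newcommand{\col}{\mathrm{col}}
\newcommand{\rc}{\mathrm{rc}}
\newcommand{\semi}{\mu_{\mathrm{sc}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vnotimes}{\,\overline{\otimes}\,}

\begin{document}

\title{Near inclusions characterize injectivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Christensen proved in 1980 that an injective von Neumann algebra which is nearly contained in another von Neumann algebra can be moved into it by a unitary close to the identity. We show that no other von Neumann algebra has this property, and that the failure is as large as possible. For every noninjective $M$ and every $\gamma>0$ there is a complete near inclusion $M\subset_{\cb,\gamma}N$ such that every linear map from $M$ to $N$ lies at distance at least $1$ from the identity map of $M$. Thus the zero map is a best linear approximation.

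The same conclusion holds when the larger algebra is prescribed, provided it is properly infinite and noninjective. We also obtain the corresponding characterization of nuclear $C^*$-algebras.
\end{abstract}

\maketitle

\section{Introduction}

The perturbation theory of operator algebras began with the conjecture of Kadison and Kastler \cite{KK} that von Neumann algebras with uniformly close unit balls are conjugate by a unitary close to the identity. Christensen \cite{Chr} introduced a one-sided form of closeness: $M$ is \emph{nearly contained} in $N$ if every contraction in $M$ is close to some element of $N$. He proved that when $M$ is injective, a sufficiently small near inclusion becomes a true inclusion after a small unitary perturbation, whatever $N$ may be. This theorem is a basic tool of the subject. For instance, Cameron, Christensen, Sinclair, Smith, White and Wiggins use it throughout their construction of the first nonamenable strongly Kadison--Kastler stable factors \cite{CCSSWW}, and in \cite{CCSSWW:PNAS} they raise the one-sided problem for general von Neumann algebras.

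The two-sided conjecture has recently been proved in full \cite{OAI1}, so injectivity is irrelevant there. Our main result shows that in the one-sided problem it is indispensable.

\begin{maintheorem}\label{TA}
Let $M$ be a noninjective von Neumann algebra and let $\gamma>0$. Then there are a faithful unital normal representation $M\subseteq\B(\Hs)$ and a von Neumann algebra $N\subseteq\B(\Hs)$ such that $M\subset_{\cb,\gamma}N$ and
\[
\sup\{\|\theta(x)-x\|:x\in M,\ \|x\|\leq1\}\geq1
\]
for every linear map $\theta:M\to N$. If $M$ has separable predual, then $\Hs$ can be taken to be separable.
\end{maintheorem}

The notation is recalled in Definition \ref{NearDef}. The constant $1$ is attained by the zero map, so it cannot be improved. No continuity, positivity or multiplicativity is asked of $\theta$. In particular, every unitary $u$ with $uMu^*\subseteq N$ has $\|u-I\|\geq1/2$. Together with Christensen's theorem, this determines which von Neumann algebras have the near inclusion property.

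\begin{maintheorem}\label{TB}
For a von Neumann algebra $M$, the following are equivalent.
\begin{enumerate}
\item\label{TB1} $M$ is injective.
\item\label{TB2} For each $\eps>0$ there is $\gamma>0$ such that, whenever $M\subset_\gamma N$ in a faithful unital normal representation of $M$, some unitary $u$ satisfies $uMu^*\subseteq N$ and $\|u-I\|<\eps$.
\item\label{TB3} There is $\gamma>0$ such that, whenever $M\subset_{\cb,\gamma}N$ in a faithful unital normal representation of $M$, some linear map $\theta:M\to N$ satisfies $\|\theta-\id_M\|<1$.
\end{enumerate}
\end{maintheorem}

One can instead fix the larger algebra and let the smaller one vary. Small complete near inclusions into an injective algebra are unitarily implemented, as one sees by taking commutants in Christensen's theorem. For properly infinite algebras this too is a characterization.

\begin{maintheorem}\label{TC}
Let $N$ be a properly infinite noninjective von Neumann algebra and let $\gamma>0$. Then there are a faithful unital normal representation $N\subseteq\B(\Hs)$ and a von Neumann algebra $Q\subseteq\B(\Hs)$ such that $Q\subset_{\cb,\gamma}N$ and $\|\theta-\id_Q\|\geq1$ for every linear map $\theta:Q\to N$.
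\end{maintheorem}

Theorem \ref{TC} strengthens the theorem of Christensen and Sinclair \cite{CS} that a properly infinite von Neumann algebra complemented in $\B(\Hs)$ is injective, since a bounded projection onto $N$ would linearize all near inclusions into $N$. We do not settle the case where the prescribed larger algebra is finite (Question \ref{FiniteQ}).

Two recent results are closest to ours. The first counterexample to the one-sided problem was given in \cite{OAI2}. There the smaller algebra is $L(\mathbb F_\infty\times\mathbb F_\infty)$, and the obstruction comes from Voiculescu's almost commuting unitaries, encoded in the two commuting free groups. The approximating elements in that example depend linearly on the element approximated, so what fails there is multiplicativity. Second, it is shown in \cite{Ulam}, following \cite{MV,AFT}, that a $C^*$-algebra is nuclear exactly when approximate $^*$-homomorphisms from it into von Neumann algebras are uniformly close to $^*$-homomorphisms. A near inclusion gives rise to an approximate $^*$-homomorphism, so Theorem \ref{TA} yields another proof that this stability forces nuclearity. Our approximate $^*$-homomorphisms are uniformly close to representations on the ambient Hilbert space, and yet are almost as far as possible from all linear maps (Corollary \ref{UlamCor}). We also mention the work of Pisier and Roydor \cite{PR}, where row and column methods are used to classify the target algebras for a related similarity problem. The proofs below do not use the results of \cite{OAI1,OAI2,Ulam,PR}.

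The strategy is to turn noninjectivity into concentration of measure. We construct a finite random family of unitaries $U_t$ with two competing features. Each fixed contraction of $M$ almost commutes with $U_t$ outside an event of extremely small probability, in an operator valued sense. On the other hand, a typical $U_t$ nearly reverses the sign of some contraction of $M$ on a fixed vector, and these contractions all lie in a subspace whose dimension is small compared with the reciprocal of that probability. We then place the representations $U_t^*(\cdot)U_t$ along the diagonal of a full Fock space. The algebra $N$ is chosen so that it nearly contains every diagonal operator supported on a rare event, while the diagonal entries of any one element of $N$ are almost constant in mean square. The first feature gives the near inclusion, and the second rules out linear maps. The gap between pointwise and linear approximation is of the kind familiar from twisted sums of Banach spaces \cite{KP}.

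Section \ref{Prelim} collects the tools. In Section \ref{Tuples} we extract suitable finite families of operators from a noninjective algebra, using results of Haagerup and Popa. The random unitaries are built in Section \ref{Random} and transferred to Fock space in Section \ref{Fock}. Theorems \ref{TA}, \ref{TB} and \ref{TC} are assembled in Section \ref{Main}.

\section{Preliminaries}\label{Prelim}

Von Neumann algebras on a Hilbert space are assumed to contain the identity operator, except that abstract subalgebras may have a smaller unit. We write $\Mat_d$ for the $d\times d$ matrices, $E_{ij}$ for the matrix units, $\Tr$ for the usual trace and $\tr$ for the normalized one.

\begin{definition}\label{NearDef}
Let $M,N\subseteq\B(\Hs)$ be $C^*$-algebras. Write $M\subseteq_\gamma N$ if for each $x\in M$ there is $y\in N$ with $\|x-y\|\leq\gamma\|x\|$, and $M\subseteq_{\cb,\gamma}N$ if $M\otimes\Mat_\nu\subseteq_\gamma N\otimes\Mat_\nu$ for all $\nu$. The symbols $\subset_\gamma$ and $\subset_{\cb,\gamma}$ mean that the corresponding relation holds for some constant smaller than $\gamma$.
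\end{definition}

\begin{theorem}[{\cite[Theorem 4.3]{Chr}}]\label{ChrThm}
If $M$ is an injective von Neumann algebra, $N$ is a von Neumann algebra and $M\subset_\gamma N$ with $\gamma<1/100$, then there is a unitary $u$ with $uMu^*\subseteq N$ and $\|u-I\|\leq150\gamma$.
\end{theorem}

\begin{proposition}[{\cite[Proposition 2.3]{CCSSWW}}]\label{Commutants}
If $M$ and $N$ are von Neumann algebras with $M\subseteq_{\cb,\gamma}N$, then $N'\subseteq_{\cb,\gamma}M'$ and $M\vnotimes\B(\ell^2)\subseteq_{\cb,\gamma}N\vnotimes\B(\ell^2)$.
\end{proposition}

For a tuple $a=(a_1,\dots,a_n)$ of operators, put
\[
\|a\|_\row=\Big\|\sum_ia_ia_i^*\Big\|^{1/2},\qquad\|a\|_\col=\Big\|\sum_ia_i^*a_i\Big\|^{1/2},
\]
and let $\|a\|_\rc$ be the larger of the two. We write $a^*=(a_1^*,\dots,a_n^*)$. The norm of $\sum_ia_i\otimes\overline{a_i}$ is always the spatial one. For $a_i\in\B(\Hs)$, it is the norm of the map $h\mapsto\sum_ia_iha_i^*$ on the Hilbert--Schmidt operators.

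The use of row and column decompositions to detect injectivity goes back to Haagerup and Pisier \cite{HP} and Pisier \cite{Pi}. The next lemma is a consequence of the interpolation theorem in \cite{Pi}; we include a direct proof.

\begin{lemma}\label{RowCol}
Let $y_1,\dots,y_n\in\B(\Hs)$ be self-adjoint with $\|\sum_iy_i\otimes\overline{y_i}\|\leq\rho$. Then there are $r_i\in\B(\Hs)$ with $y_i=r_i+r_i^*$ and $\|r\|_\row\leq\sqrt\rho$.
\end{lemma}

\begin{proof}
The hypothesis passes to compressions and the conclusion passes to weak$^*$ limits, so we may assume that $\dim\Hs<\infty$. The tuples $(r_i+r_i^*)_i$ with $\|r\|_\row\leq\sqrt\rho$ form a compact convex set. For a self-adjoint tuple $t$, the maximum of $\sum_i\Tr(t_i(r_i+r_i^*))$ over this set is $2\sqrt\rho\,\Tr(a)$, where $a=(\sum_it_i^2)^{1/2}$. By the Hahn--Banach theorem it suffices to show that $\sum_i\Tr(t_iy_i)\leq\sqrt\rho\,\Tr(a)$.

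Compressing to the support of $a$, assume that $a$ is invertible. Then
\begin{align*}
\sum_i\|a^{-1/4}t_ia^{-1/4}\|_2^2&=\sum_i\Tr\big((a^{-1/2}t_i)^2\big)\leq\sum_i\Tr(a^{-1}t_i^2)=\Tr(a),\\
\sum_i\|a^{1/4}y_ia^{1/4}\|_2^2&=\Tr\Big(a^{1/2}\sum_iy_ia^{1/2}y_i\Big)\leq\rho\,\Tr(a),
\end{align*}
and the Cauchy--Schwarz inequality completes the proof.
\end{proof}

Throughout, $g=(g_1,\dots,g_n)$ is a standard Gaussian vector in $\mathbb R^n$, and $\E$ denotes expectation in $g$. For a tuple $a$ on $\Hs$, put $a(g)=\sum_ig_ia_i$. For an $\Hs$-valued function $\zeta$ of $g$, put $\|\zeta\|_{L^2}=(\E\|\zeta\|^2)^{1/2}$. Let $\Ps_j$ be the space of $\Hs$-valued polynomials of degree at most $j$, with this norm, so that $\Ps_0=\Hs$.

The partial derivative $\partial_i$ has adjoint $\partial_i^*=g_i-\partial_i$ on polynomials, and $\partial_i\partial_j^*=\partial_j^*\partial_i+\delta_{ij}$. The operator $\sum_i\partial_i^*\partial_i$ acts as multiplication by $j$ on the Hermite polynomials of degree $j$. Hence
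\begin{equation}\label{Number}
\sum_i\|\partial_i\zeta\|_{L^2}^2\leq j\|\zeta\|_{L^2}^2,\qquad\zeta\in\Ps_j.
\end{equation}
Multiplication by $a(g)$ is $a^++a^-$, where $a^+=\sum_i\partial_i^*\otimes a_i$ and $a^-=\sum_i\partial_i\otimes a_i$. The following is a standard form of the operator Khintchine inequality; compare \cite{Bu}.

\begin{lemma}\label{Gauss}
We have $\|a^-|_{\Ps_j}\|\leq\sqrt j\,\|a\|_\row$ and $\|a^+|_{\Ps_j}\|\leq\sqrt{j+1}\,\|a\|_\col$. Consequently, for tuples $a^{(1)},\dots,a^{(J)}$ and a unit vector $\zeta\in\Hs$,
\begin{equation}\label{Product}
\|a^{(1)}(g)\cdots a^{(J)}(g)\zeta\|_{L^2}\leq2^J\sqrt{J!}\,\prod_{j=1}^J\|a^{(j)}\|_\rc.
\end{equation}
\end{lemma}

\begin{proof}
The first estimate follows from \eqref{Number}, since $\|\sum_ia_i\zeta_i\|^2\leq\|a\|_\row^2\sum_i\|\zeta_i\|^2$. The second follows because $a^+:\Ps_j\to\Ps_{j+1}$ is the adjoint of $(a^*)^-:\Ps_{j+1}\to\Ps_j$. Thus $a(g):\Ps_j\to\Ps_{j+1}$ has norm at most $2\sqrt{j+1}\,\|a\|_\rc$, which gives \eqref{Product}.
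\end{proof}

Noninjectivity enters through the following criterion, which is due to Connes \cite{Co} in the factor case.

\begin{theorem}[{\cite[Lemma 2.2]{Ha}}]\label{HaThm}
If $P$ is a finite noninjective von Neumann algebra, then there are a nonzero central projection $z\in P$ and unitaries $u_1,\dots,u_l$ of $zP$ with $\|\sum_ju_j\otimes\overline{u_j}\|<l$.
\end{theorem}

Finally, we need two facts about freeness. In both, $P$ is a type II$_1$ von Neumann algebra with separable predual and a faithful normal tracial state $\tau$. We write $E_\Z$ for its center-valued trace and $P^\omega$ for its tracial ultrapower.

\begin{theorem}[Popa]\label{PopaThm}
There is a unitary $v\in P^\omega$ such that the algebras $v^iPv^{-i}$, $i\in\mathbb Z$, are free with amalgamation over $\Z(P)$.
\end{theorem}

This follows from \cite[Theorem 0.1(a)]{Po}, which gives the following. Suppose that $P$ lies in a II$_1$ factor $\widetilde P$ and that no corner of $P$ embeds into $D=P'\cap\widetilde P$ inside $\widetilde P$. Then for each separable subspace $\mathcal X\subseteq\widetilde P^\omega\ominus D^\omega$ there is a diffuse algebra $\mathcal A\subseteq P^\omega$ such that $E_{D^\omega}$ vanishes on all alternating words $a_0x_1a_1\cdots x_ja_j$ with $x_i\in\mathcal X$ and $a_i\in\mathcal A\ominus\mathbb C$. Take $\widetilde P=P*L(\mathbb Z)$, for which $D=\Z(P)$ is abelian, take $\mathcal X=P\ominus\Z(P)$, and let $v$ be a Haar unitary in $\mathcal A$.

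The second fact is Voiculescu's inequality \cite{Vo}, in the amalgamated form of \cite[Proposition 7.1]{Ju}. If $b_i$ are self-adjoint elements of subalgebras which are free with respect to a conditional expectation $E$, and $E(b_i)=0$, then
\begin{equation}\label{Voic}
\Big\|\sum_ib_i\Big\|\leq\max_i\|b_i\|+2\Big\|\sum_iE(b_i^2)\Big\|^{1/2}.
\end{equation}

\section{Finite families in noninjective algebras}\label{Tuples}

The objective of this section is Proposition \ref{Data}, which contains all the information about $M$ that is used later. We first locate a noninjective finite algebra in the centralizer of a state, which need not be normal.

\begin{lemma}\label{FinitePiece}
Let $M$ be a noninjective von Neumann algebra and let $d\in\mathbb N$. Then there are a type ${\mathrm{II}}_1$ algebra $P$ with separable predual and faithful normal tracial state $\tau$, a copy of $\Mat_d\otimes P$ in $M$, a state $\varphi$ on $M$, and unitaries $u_1,\dots,u_l\in P$, such that:
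\begin{enumerate}[(i)]
\item $\varphi$ extends $\tr\otimes\tau$, and $\varphi(ax)=\varphi(xa)$ for $a\in\Mat_d\otimes P$ and $x\in M$;
\item $\|\sum_ju_j\otimes\overline{u_j}\|<l$.
\end{enumerate}
\end{lemma}

\begin{proof}
Passing to a central summand, we may assume that $M$ is either finite or properly infinite. We claim that there is a conditional expectation $E$, not necessarily normal, from $M$ onto a semifinite noninjective von Neumann subalgebra $C$. If $M$ is finite, take $C=M$. Otherwise identify $M$ with $M\vnotimes\B(L^2(\mathbb R))$, and let $C$ be the crossed product of $M$ by a modular group, which is semifinite. The algebra $C$ is the fixed point algebra of an action of $\mathbb R$ on $M\vnotimes\B(L^2(\mathbb R))$, and $M$ is isomorphic to the fixed point algebra of the dual action on $C$; see \cite[Chapters X and XII]{Ta}. Averaging with an invariant mean gives conditional expectations onto both fixed point algebras. The first is $E$, and the second shows that $C$ is not injective.

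The finite projections of $C$ form a net increasing to $1$. If every corresponding corner $eCe$ were injective, a point-weak$^*$ limit of contractive projections onto these corners would be a contractive projection onto $C$. So some finite corner $eCe$ is noninjective. Removing its type I part, we may assume that it is of type II$_1$, and write $eCe=\Mat_d\otimes P_1$ with $P_1$ noninjective.

Theorem \ref{HaThm} gives a central projection $z\in P_1$ and unitaries $u_j$ of $zP_1$ satisfying (ii). After shrinking $z$, the algebra $zP_1$ has a faithful normal tracial state $\tau$. Put $p=1\otimes z$ and $\varphi(x)=(\tr\otimes\tau)(pE(x)p)$. Let $P$ be generated by the $u_j$ and a unital hyperfinite II$_1$ subfactor of $zP_1$. Condition (i) follows from the bimodule property of $E$.
\end{proof}

A Gaussian sum of elements of $P$ may have very large norm on a projection of small trace. The next lemma removes this behavior, for all coefficients at once.

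\begin{lemma}\label{Cut}
Let $(P,\tau)$ be as in Theorem \ref{PopaThm}, and let $a_1,\dots,a_{n_0}\in P$ be self-adjoint with $\sum_ja_j^2=1$ and $E_\Z(a_j)=0$. Given $\beta>0$, there are unitaries $v_1,\dots,v_{n_0}\in P$ and a projection $q\in P$ such that $\tau(1-q)\leq\beta$ and
\[
\Big\|\sum_{i,j}G_{ij}\,v_ia_jv_i^*\,q\Big\|\leq4\|G\|
\]
for every real $n_0\times n_0$ matrix $G$, where $\|G\|$ is the operator norm.
\end{lemma}

\begin{proof}
Put $a_{G,i}=\sum_jG_{ij}a_j$. Then
\[
\sum_ia_{G,i}^2=\sum_{j,j'}(G^*G)_{jj'}a_ja_{j'}\leq\|G\|^2.
\]
With $v$ as in Theorem \ref{PopaThm}, inequality \eqref{Voic} gives $\|\sum_iv^ia_{G,i}v^{-i}\|\leq3\|G\|$ in $P^\omega$.

Represent $v$ by a sequence of unitaries $w_k\in P$, and put $S_k(G)=\sum_iw_k^ia_{G,i}w_k^{-i}$. Let $q_k(G)$ be the spectral projection of $S_k(G)$ for $[-7/2,7/2]$. If $\|G\|=1$, then $\tau(1-q_k(G))\to0$ along $\omega$.

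Fix a finite $1/8$-net $\mathcal G$ in the unit sphere of the real $n_0\times n_0$ matrices. Choose $k$ with $\sum_{G\in\mathcal G}\tau(1-q_k(G))\leq\beta$, and put $v_i=w_k^i$ and $q=\bigwedge_{G\in\mathcal G}q_k(G)$. Then $\tau(1-q)\leq\beta$. The linear map $G\mapsto S_k(G)q$ is bounded by $7/2$ on $\mathcal G$, so its norm is at most $(7/2)/(1-1/8)=4$.
\end{proof}

In the next statement, $M$ acts in standard form on $L^2(M)$, with modular conjugation $J$. An essential point is that $n$ is bounded by a fixed power of $1/\rho$.

\begin{proposition}\label{Data}
Let $M$ be noninjective and let $d$ be a power of $2$. Then there is $\kappa>0$ such that, for arbitrarily small $\rho\in(0,1)$, one can find an integer $n\leq\rho^{-\kappa}$, a projection $p'\in M'$, a unit vector $\xi_0\in p'L^2(M)$, self-adjoint contractions $x_1,\dots,x_n\in M$ and self-adjoint operators $y_1,\dots,y_n\in p'M'p'$ with the following properties:
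\begin{enumerate}[(i)]
\item\label{Data1} $\sum_iy_i^2=p'$ and $\|\sum_iy_i\otimes\overline{y_i}\|\leq\rho$;
\item\label{Data2} $\|\sum_{i,j}E_{ji}\otimes y_iy_j\|\leq1/d$;
\item\label{Data3} $\sum_i\|(x_i-y_i)\xi_0\|^2\leq\rho$;
\item\label{Data4} $\E\|x(g)\|\leq8d$.
\end{enumerate}
\end{proposition}

\begin{proof}
Apply Lemma \ref{FinitePiece} with $2d$ in place of $d$, and write the resulting subalgebra as $\Mat_d\otimes P$, where $P=\Mat_2\otimes P_0$ and $u_1,\dots,u_l\in P_0$. Let $p$ be its unit, and let $\tau$ denote the trace of $P$. Choose $\lambda\in(0,1)$ with $\|\sum_ju_j\otimes\overline{u_j}\|\leq\lambda l$. For a large integer $L$ put $\rho=\lambda^L$.

Let $w$ run over the $l^L$ products $u_{j_1}\cdots u_{j_L}$. Let $a_1,\dots,a_{n_0}\in P$, where $n_0=2l^L$, be the real and imaginary parts of the operators $l^{-L/2}\,\mathrm{diag}(1,-1)\otimes w$. Then $\sum_ja_j^2=1$ and $E_\Z(a_j)=0$. For any operator $w$ we have
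\[
\operatorname{Re}w\otimes\overline{\operatorname{Re}w}+\operatorname{Im}w\otimes\overline{\operatorname{Im}w}=\operatorname{Re}(w\otimes\overline w),
\]
so $\|\sum_ja_j\otimes\overline{a_j}\|\leq\rho$. Take $v_i$ and $q$ from Lemma \ref{Cut} with $\beta=\rho/8$, and let $(b_\alpha)$ be the family of the $n_0^2$ operators $n_0^{-1/2}v_ia_jv_i^*$. Then $\sum_\alpha b_\alpha^2=1$ and $\|\sum_\alpha b_\alpha\otimes\overline{b_\alpha}\|\leq\rho$. A real $n_0\times n_0$ matrix with independent standard Gaussian entries has expected norm at most $2\sqrt{n_0}$ \cite[Theorem II.13]{DS}. Therefore
\begin{equation}\label{bnorm}
\E\|qb(g)q\|\leq8.
\end{equation}

Let $\sigma_1,\dots,\sigma_{d^2}\in\Mat_d$ be the tensor products of Pauli matrices. They are self-adjoint unitaries which are orthonormal for $\tr$, and $\sum_h\sigma_hc\,\sigma_h=d^2\tr(c)1$ for $c\in\Mat_d$. Let $(s_i)_{i=1}^n$ be the family of the operators $d^{-1}\sigma_h\otimes b_\alpha$, and define
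\[
p'=JpJ,\qquad y_i=Js_iJ,\qquad x_i=(1\otimes q)s_i(1\otimes q).
\]
Here $n=4d^2l^{2L}$, which is at most $\rho^{-\kappa}$ for large $L$ if $\kappa=1+2\log l/\log(1/\lambda)$. Property (\ref{Data1}) is clear. Property (\ref{Data4}) follows by applying \eqref{bnorm} for each of the $d^2$ values of $h$.

For (\ref{Data2}) we may replace $y_i$ by $s_i$. The operator in question is then $T_0\otimes T_1$, where
\[
T_0=d^{-2}\sum_{h,h'}E_{h'h}\otimes\sigma_h\sigma_{h'},\qquad T_1=\sum_{\alpha,\alpha'}E_{\alpha'\alpha}\otimes b_\alpha b_{\alpha'}.
\]
We have
\[
T_0^*T_0=d^{-4}\sum_{h,h',h''}E_{h''h}\otimes\sigma_{h'}\sigma_{h''}\sigma_h\sigma_{h'}=d^{-2}I.
\]
Also $\|T_1\|\leq1$, because for any vectors $\zeta_\alpha$,
\[
\sum_{\alpha'}\Big\|\sum_\alpha b_\alpha b_{\alpha'}\zeta_\alpha\Big\|^2\leq\sum_{\alpha,\alpha'}\|b_{\alpha'}\zeta_\alpha\|^2=\sum_\alpha\|\zeta_\alpha\|^2.
\]

It remains to find $\xi_0$. The operators $p,s_1,\dots,s_n$ lie in the span of finitely many unitaries $u\in M$ which leave $\varphi$ invariant. Normal states are weak$^*$ dense in the state space. So Day's convexity argument gives a net of normal states $\psi$ which converges weak$^*$ to $\varphi$ and has $\|u\psi u^*-\psi\|\to0$ for each of these $u$. Let $\xi_\psi$ be the vector in the positive cone representing $\psi$. The Powers--St{\o}rmer inequality \cite[Lemma 2.10]{Ha0} gives $\|u\xi_\psi-Ju^*J\xi_\psi\|\to0$. By linearity, $\|(s_i-y_i)\xi_\psi\|\to0$ and $\|(p-p')\xi_\psi\|\to0$. Since $\varphi(p)=1$, we get $\|p'\xi_\psi-\xi_\psi\|\to0$. Moreover,
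\[
\sum_i\|(x_i-y_i)\xi_\psi\|^2\longrightarrow\sum_i\varphi\big((x_i-s_i)^2\big)\leq4\tau(1-q)\leq\rho/2.
\]
So we can take $\xi_0=p'\xi_\psi/\|p'\xi_\psi\|$ for a suitable $\psi$.
\end{proof}

\section{Random unitary perturbations}\label{Random}

Suppose that we are given the data of Proposition \ref{Data}, and regard the $y_i$ as operators on $\Hs=p'L^2(M)$. By Lemma \ref{RowCol}, write $y_i=r_i+r_i^*$ with $r_i\in\B(\Hs)$ and $\|r\|_\row\leq\sqrt\rho$. Then
\[
\|r\|_\col\leq\|y\|_\col+\|r^*\|_\col\leq2.
\]
Let $\Ks=\Hs\oplus\Hs$, and let $\iota:M\to\B(\Ks)$ be the unital normal representation $\iota(x)=x|_\Hs\oplus x|_\Hs$. Define the random operators
\begin{equation}\label{Udef}
X=r(g),\qquad Y=y(g),\qquad A=\begin{pmatrix}0&X^*\\X&0\end{pmatrix},\qquad U=e^{i\pi A},
\end{equation}
and put $F(x)=U^*\iota(x)U-\iota(x)$. We use the same notation for $x\in M\otimes\Mat_\nu$, with all operators amplified.

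The first lemma says that any given element of $M$ is very unlikely to be moved much.

\begin{lemma}\label{Moments}
For each $m\in\mathbb N$ there is a constant $C_m$, depending only on $m$, such that $\|\E F(x)^{2m}\|\leq C_m^2\rho^m$ for all $\nu$ and all self-adjoint contractions $x\in M\otimes\Mat_\nu$.
\end{lemma}

\begin{proof}
Write $A=\sum_ig_iA_i$, so that $\|(A_i)\|_\rc\leq2$. Since $x$ commutes with $y_i$, we have $[r_i,x]=-[r_i^*,x]$. The left side shows that this tuple has row norm at most $2\sqrt\rho$, and the right side gives the same bound for its column norm. Hence $B=[A,\iota(x)]$ has the form $\sum_ig_iB_i$ with $\|(B_i)\|_\rc\leq2\sqrt\rho$.

Now
\[
F(x)=\sum_{j\geq1}\frac{(-i\pi)^j}{j!}\,\ad(A)^{j-1}(B),
\]
and $\ad(A)^{j-1}(B)$ is a signed sum of $2^{j-1}$ products of $j$ factors, of which one is $B$ and the others are $A$. Expand $F(x)^m$ accordingly. The absolute values of the coefficients of the products of length $J$ sum to at most $(2\pi m)^J/J!$. Each such product has $m$ factors $B$ and $J-m$ factors $A$. By \eqref{Product}, it sends a unit vector $\zeta$ to a function of $L^2$-norm at most $4^J\sqrt{J!}\,\rho^{m/2}$. Thus
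\[
\|F(x)^m\zeta\|_{L^2}\leq C_m\rho^{m/2},\qquad C_m=\sum_{J\geq0}\frac{(8\pi m)^J}{\sqrt{J!}}<\infty.
\]
As $F(x)$ is self-adjoint, this is the required estimate.
\end{proof}

The next lemma reflects the fact that, on the vectors which concern us, $X$ behaves like the unilateral shift. Let $\semi$ be the semicircle law on $[-2,2]$.

\begin{lemma}\label{Shift}
For each polynomial $f$ there is a constant $K_f$, depending only on $f$, such that
\[
\|(XX^*-I)f(Y)\xi_0\|_{L^2}\leq\Big|\int f\,d\semi\Big|+K_f\big(d^{-1}+\sqrt\rho\big).
\]
\end{lemma}

\begin{proof}
Put $C=y^+$ and $C^*=y^-$, so that $Y=C+C^*$ and $C^*\xi_0=0$. By Lemma \ref{Gauss}, each of $C$, $C^*$, $X$ and $X^*$ maps $\Ps_j$ into $\Ps_{j+1}$ with norm at most $4\sqrt{j+1}$. Also
\[
X-C=r^--(r^*)^+=-(X^*-C^*),
\]
and this operator has norm at most $2\sqrt{(j+1)\rho}$ on $\Ps_j$. It therefore suffices to prove the estimate with $CC^*$ in place of $XX^*$.

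The commutation relations and $\sum_iy_i^2=I$ give
\[
\langle(C^*C-I)\zeta,\zeta'\rangle=\sum_{i,i'}\langle y_iy_{i'}\,\partial_i\zeta,\partial_{i'}\zeta'\rangle.
\]
By Proposition \ref{Data} (\ref{Data2}) and \eqref{Number}, $C^*C-I$ has norm at most $j/d$ on $\Ps_j$. Hence $Y\xi_0=C\xi_0$, and for $j\geq1$,
\[
YC^j\xi_0=C^{j+1}\xi_0+C^{j-1}\xi_0+O(1/d),\qquad(CC^*-I)C^j\xi_0=O(1/d),
\]
with constants depending only on $j$.

Let $S$ be the unilateral shift on the basis $(\delta_j)_{j\geq0}$, and write $f(S+S^*)\delta_0=\sum_jf_j\delta_j$. Then $f_0=\int f\,d\semi$. Induction on the degree of $f$ shows that $f(Y)\xi_0=\sum_jf_jC^j\xi_0+O(1/d)$. Consequently
\[
(CC^*-I)f(Y)\xi_0=-f_0\xi_0+O(1/d),
\]
with constants depending only on $f$.
\end{proof}

We now combine these estimates. In the following proposition, $\chi_\eps$ is the characteristic function of $\{\lambda\in\mathbb R:|\lambda|>\eps\}$.

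\begin{proposition}\label{Key}
Let $M$ be noninjective and let $0<\eps<1$. Then there are a projection $p'\in M'$, with associated representation $\iota$ of $M$ on $\Ks=p'L^2(M)\oplus p'L^2(M)$, a unit vector $\xi\in\Ks$, a number $s\geq1$, a finite set $T$ with probability weights $\mu_t>0$, and unitaries $U_t\in\B(\Ks)$, such that the maps $F_t(x)=U_t^*\iota(x)U_t-\iota(x)$ have the following properties.
\begin{enumerate}[(i)]
\item\label{Key1} For all $\nu$ and all self-adjoint contractions $x\in M\otimes\Mat_\nu$,
\[
\Big\|\sum_t\mu_t\,\chi_\eps(F_t(x))\Big\|\leq\frac{\eps^2}{s^2}.
\]
\item\label{Key2} Suppose that $\Delta_t:M\to\Ks$ are linear maps with
\begin{equation}\label{DeltaSmall}
\sum_t\mu_t\|\Delta_t(x)\|^2\leq\frac{4\|x\|^2}{s^2},\qquad x\in M.
\end{equation}
Then $\|F_t(x)\xi-\Delta_t(x)\|\geq2-\eps$ for some $t\in T$ and some contraction $x\in M$.
\end{enumerate}
\end{proposition}

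\begin{proof}
Put $\alpha=\eps/52$. We choose the parameters in the following order.
\begin{itemize}
\item By the Riemann--Lebesgue lemma, fix $k>0$ with $|\int e^{ik\lambda}\,d\semi(\lambda)|\leq\alpha$.
\item Fix $D_0$ with $(2k)^{D_0}/\sqrt{D_0!}\leq\alpha$, and let $f$ be the Taylor polynomial of $e^{ik\lambda}$ of degree $D_0-1$. Then $|e^{ik\lambda}-f(\lambda)|\leq|k\lambda|^{D_0}/D_0!$ for real $\lambda$, and so $|\int f\,d\semi|\leq2\alpha$.
\item Fix a power $d$ of $2$ with $\pi K_f/d\leq\alpha$.
\item Fix a polynomial $h$, of degree $D$ say, with $|e^{ik\lambda}-h(\lambda)|\leq\alpha$ on $[-32d,32d]$.
\item Take $\kappa$ from Proposition \ref{Data}, and fix an integer $m>2(\kappa D+1)$.
\end{itemize}
Finally, take the data of Proposition \ref{Data} for a value of $\rho$ which is sufficiently small in terms of all these choices. Put
\[
s=\rho^{-(\kappa D+1)},\qquad\xi=(0,\xi_0),\qquad z=e^{ikx(g)}.
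\]
Thus $z$ is a random unitary in $M$. We first show that, for small $\rho$,
\begin{equation}\label{Flip}
\|F(z)\xi+2\iota(z)\xi\|_{L^2}\leq10\alpha.
\end{equation}

The vector on the left is $U^*\iota(z)(U-I)\xi+(U^*+I)\iota(z)\xi$. Since $A\xi=(X^*\xi_0,0)$, the first term has $L^2$-norm at most
\[
\pi\|X^*\xi_0\|_{L^2}=\pi\Big(\sum_i\|r_i^*\xi_0\|^2\Big)^{1/2}\leq\pi\sqrt\rho.
\]
The self-adjoint operators $x(g)$ and $Y$ commute. So Proposition \ref{Data} (\ref{Data3}) gives $\|(z-e^{ikY})\xi_0\|_{L^2}\leq k\sqrt\rho$. By \eqref{Product} and the choice of $D_0$, we also have $\|(e^{ikY}-f(Y))\xi_0\|_{L^2}\leq\alpha$. Replacing $\iota(z)\xi$ by $(0,f(Y)\xi_0)$ therefore changes the second term by at most $2k\sqrt\rho+2\alpha$. Finally, $|e^{-i\pi\lambda}+1|\leq\pi|\lambda^2-1|$ for real $\lambda$, so the spectral theorem and Lemma \ref{Shift} give
\begin{align*}
\|(U^*+I)(0,f(Y)\xi_0)\|_{L^2}&\leq\pi\|(XX^*-I)f(Y)\xi_0\|_{L^2}\\
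&\leq2\pi\alpha+\alpha+\pi K_f\sqrt\rho.
\end{align*}
The total is $(3+2\pi)\alpha+O(\sqrt\rho)$, which proves \eqref{Flip}.

Next we discretize. The function $g\mapsto U$ is norm continuous and bounded. So we can choose a partition $T$ of $\mathbb R^n$ into finitely many Borel sets of positive Gaussian measure $\mu_t$, and unitaries $U_t$, which make $\E\|U_{t(g)}-U\|$ as small as we wish. Here $t(g)$ is the cell containing $g$. For every contraction $x$, at any matrix level,
\[
\|F_{t(g)}(x)-F(x)\|\leq2\|U_{t(g)}-U\|,
\]
and both $F_{t(g)}(x)$ and $F(x)$ have norm at most $2$. By Lemma \ref{Moments} and \eqref{Flip}, we can thus arrange that
\begin{gather}
\Big\|\sum_t\mu_tF_t(x)^{2m}\Big\|\leq(C_m^2+1)\rho^m,\label{Disc1}\\
\E\|F_{t(g)}(z)\xi+2\iota(z)\xi\|\leq11\alpha,\label{Disc2}
\end{gather}
where \eqref{Disc1} holds for all self-adjoint contractions $x\in M\otimes\Mat_\nu$ and all $\nu$.

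(\ref{Key1}). We have $\chi_\eps(\lambda)\leq(\lambda/\eps)^{2m}$, and $s^2\rho^m\to0$ as $\rho\to0$ by the choice of $m$. So (\ref{Key1}) follows from \eqref{Disc1} when $\rho$ is small.

(\ref{Key2}). Put $w=h(x(g))$. For $j\leq D$, the operator $x(g)^j$ is a sum of $n^j$ terms $g_{i_1}\cdots g_{i_j}\,x_{i_1}\cdots x_{i_j}$, and each $x_{i_1}\cdots x_{i_j}$ is a fixed contraction in $M$. Linearity, the Cauchy--Schwarz and H\"older inequalities and \eqref{DeltaSmall} give
\[
\E\|\Delta_{t(g)}(x(g)^j)\|\leq n^j\,(\E g_1^{2j})^{1/2}\,\frac2s.
\]
Since $n^D/s\leq\rho$, it follows that $\E\|\Delta_{t(g)}(w)\|\leq\alpha$ once $\rho$ is small in terms of $h$ and $\alpha$.

Apply Markov's inequality to this estimate, to \eqref{Disc2} and to Proposition \ref{Data} (\ref{Data4}). Each of the inequalities
\[
\|\Delta_{t(g)}(w)\|\leq4\alpha,\qquad\|F_{t(g)}(z)\xi+2\iota(z)\xi\|\leq44\alpha,\qquad\|x(g)\|\leq32d
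\]
fails with probability at most $1/4$, so all three hold for some $g$. Fix such a $g$ and put $t=t(g)$. The third inequality gives $\|w-z\|\leq\alpha$. Hence $\|w\|\leq1+\alpha$ and
\[
\|F_t(w)\xi-\Delta_t(w)\|\geq2-44\alpha-2\alpha-4\alpha=2-50\alpha.
\]
The contraction $w/(1+\alpha)$ has the required property, because $(2-50\alpha)/(1+\alpha)\geq2-52\alpha$.
\end{proof}

\section{Near inclusions on Fock space}\label{Fock}

Fix $\eps\in(0,1)$ and the objects of Proposition \ref{Key}, and put $\eta_t=s\sqrt{\mu_t}$. Let $\Fs$ be the full Fock space over a Hilbert space with orthonormal basis $\{e_t,f_t:t\in T\}$, and let $\Omega$ be its vacuum vector. Write $\ell(a)$ and $r(a)$ for the left and right creation operators. They satisfy $[\ell(a),r(b)]=0$ and $[\ell(a)^*,r(b)]=\langle b,a\rangle P_\Omega$, where $P_\Omega$ is the projection onto $\mathbb C\Omega$.

We use Shlyakhtenko's generalized circular elements \cite{Sh},
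\[
c_t=\ell(e_t)+\eta_t\ell(f_t)^*,\qquad c_t'=r(f_t)^*+\eta_tr(e_t).
\]
For $t,u\in T$, the relations above give
\[
[c_t,c_u']=0,\qquad[c_t,(c_u')^*]=\delta_{tu}\eta_t(-P_\Omega+P_\Omega)=0.
\]
Let $Q_0\subseteq\B(\Fs)$ be the von Neumann algebra generated by the $c_t'$, so that $c_t\in Q_0'$. The projections $p_t=\ell(e_t)\ell(e_t)^*$ are mutually orthogonal. On $\Fs\otimes\Ks$ define
\begin{gather*}
N=Q_0'\vnotimes\B(\Ks),\qquad W=\sum_tp_t\otimes U_t+\Big(I-\sum_tp_t\Big)\otimes I,\\
\Pi(x)=W^*(I\otimes\iota(x))W=I\otimes\iota(x)+\sum_tp_t\otimes F_t(x).
\end{gather*}
Then $W$ is unitary and $\Pi$ is a unital normal representation of $M$.

\begin{lemma}\label{NearLem}
For all $\nu$ and all $x\in M\otimes\Mat_\nu$, there is $y\in N\otimes\Mat_\nu$ with $\|\Pi(x)-y\|\leq7\eps\|x\|$. In particular, $\Pi(M)\subseteq_{\cb,7\eps}N$.
\end{lemma}

\begin{proof}
By passing to $\left(\begin{smallmatrix}0&x\\x^*&0\end{smallmatrix}\right)$ and scaling, we may assume that $x$ is a self-adjoint contraction. Put $G_t=F_t(x)\chi_\eps(F_t(x))$. Then $\|F_t(x)-G_t\|\leq\eps$ and $|G_t|\leq2\chi_\eps(F_t(x))$. Proposition \ref{Key} (\ref{Key1}) therefore gives
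\[
\Big\|\sum_t\eta_t^2G_t\Big\|\leq2\eps^2,\qquad\Big\|\sum_t\eta_t^2G_t^2\Big\|\leq4\eps^2.
\]
Define
\[
y=I\otimes\iota(x)+\sum_tc_tc_t^*\otimes G_t\in N\otimes\Mat_\nu.
\]
We have $c_tc_t^*=p_t+\eta_t(v_t+v_t^*)+\eta_t^2I$, where the operators $v_t=\ell(e_t)\ell(f_t)$ are isometries with orthogonal ranges. Hence $\|\sum_t\eta_tv_t\otimes G_t\|=\|\sum_t\eta_t^2G_t^2\|^{1/2}\leq2\eps$, and
\[
\|\Pi(x)-y\|\leq\max_t\|F_t(x)-G_t\|+4\eps+2\eps^2\leq7\eps.
\]
The last statement follows because every element of $\Pi(M)\otimes\Mat_\nu$ has a preimage of the same norm.
\end{proof}

The element $y$ was obtained by a spectral truncation, and so depends nonlinearly on $x$. We now show that this cannot be avoided. For $a\in\Fs$, let $V_a:\Ks\to\Fs\otimes\Ks$ be the operator $\zeta\mapsto a\otimes\zeta$.

\begin{lemma}\label{SourceLem}
Every linear map $\theta:M\to N$ satisfies $\|\theta-\Pi\|\geq1-\eps/2$.
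\end{lemma}

\begin{proof}
For $y\in\B(\Fs\otimes\Ks)$, put $y_{[t]}=V_{e_t}^*yV_{e_t}$ and $y_{[0]}=V_\Omega^*yV_\Omega$. Note that
\[
c_t'\Omega=\eta_te_t,\qquad(c_t')^*e_t=e_t\otimes f_t+\eta_t\Omega.
\]
If $y\in N$, then $y$ commutes with $c_t'\otimes I$. Multiplying this relation by $V_{e_t}^*$ on the left and $V_\Omega$ on the right gives
\[
\eta_t(y_{[t]}-y_{[0]})=V_{e_t\otimes f_t}^*\,y\,V_\Omega.
\]
The vectors $e_t\otimes f_t$ are orthonormal, so
\begin{equation}\label{Diagonal}
\sum_t\mu_t\|(y_{[t]}-y_{[0]})\xi\|^2\leq\frac{\|y\|^2}{s^2},\qquad y\in N.
\end{equation}

We may assume that $c=\|\theta-\Pi\|\leq1$, so that $\|\theta\|\leq2$. By \eqref{Diagonal}, the linear maps $\Delta_t(x)=(\theta(x)_{[t]}-\theta(x)_{[0]})\xi$ satisfy \eqref{DeltaSmall}. Since $\Pi(x)_{[t]}-\Pi(x)_{[0]}=F_t(x)$, we have $\|F_t(x)\xi-\Delta_t(x)\|\leq2c\|x\|$ for all $t$ and $x$. Proposition \ref{Key} (\ref{Key2}) now gives $2c\geq2-\eps$.
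\end{proof}

By Proposition \ref{Commutants}, we also have the near inclusion of commutants
\begin{equation}\label{Dual}
Q_0\otimes I\subseteq_{\cb,7\eps}\Pi(M)'.
\end{equation}
This one cannot be linearized either. We treat completely bounded maps here, and remove that restriction in the proof of Theorem \ref{TC}.

\begin{lemma}\label{TargetLem}
Every linear map $\theta:Q_0\otimes I\to\Pi(M)'$ satisfies $\|\theta-\id\|_{\cb}\geq1-\eps/2$.
\end{lemma}

\begin{proof}
Assume that $c=\|\theta-\id\|_{\cb}\leq1$. By Wittstock's extension theorem \cite[Theorem 8.2]{Pa}, the map
\[
a\mapsto W\big(a\otimes I-\theta(a\otimes I)\big)W^*,\qquad a\in Q_0,
\]
extends to a map $\Psi:\B(\Fs)\to\B(\Fs\otimes\Ks)$ with $\|\Psi\|_{\cb}\leq c$. We have $V_{e_t}^*W(c_t'\otimes I)W^*V_\Omega=\eta_tU_t$. Hence $U_t=w_t+a_t+b_t$, where
\begin{gather*}
w_t=\eta_t^{-1}V_{e_t}^*W\theta(c_t'\otimes I)W^*V_\Omega,\\
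a_t=V_{e_t}^*\Psi(r(e_t))V_\Omega,\qquad b_t=\eta_t^{-1}V_{e_t}^*\Psi(r(f_t)^*)V_\Omega.
\end{gather*}
The operator $w_t$ commutes with $\iota(M)$, because $W\Pi(M)'W^*=(I\otimes\iota(M))'$. Clearly $\|a_t\|\leq c$. The column with entries $r(f_t)^*$ is a contraction, so $\sum_t\eta_t^2b_t^*b_t\leq c^2I$; that is, $\sum_t\mu_tb_t^*b_t\leq c^2s^{-2}I$.

It follows that the linear maps $\Delta_t(x)=U_t^*[\iota(x),b_t]\xi$ satisfy \eqref{DeltaSmall}. Since $F_t(x)=U_t^*[\iota(x),U_t]$, we have
\[
\|F_t(x)\xi-\Delta_t(x)\|=\|[\iota(x),a_t]\xi\|\leq2c\|x\|.
\]
Proposition \ref{Key} (\ref{Key2}) again gives $2c\geq2-\eps$.
\end{proof}

\section{Characterizations of injectivity}\label{Main}

We can now prove the theorems stated in the introduction. In the first and third proofs, $(\eps_k)_{k\geq1}$ is a sequence in $(0,1)$ with $\eps_k\to0$ and $7\eps_k\leq\gamma/2$.

\begin{proof}[Proof of Theorem \ref{TA}]
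For $k\geq1$, let $\Pi_k$ and $N_k$ be given by Section \ref{Fock} with $\eps=\eps_k$. Let $\Pi_0$ be the standard representation of $M$, and put $N_0=\Pi_0(M)$. The representation $\Pi=\bigoplus_{k\geq0}\Pi_k$ is faithful, unital and normal. It acts on a separable Hilbert space if $M$ has separable predual.

Let $N=\bigoplus_{k\geq0}N_k$ be the von Neumann algebra direct sum. Lemma \ref{NearLem} gives $\Pi(M)\subseteq_{\cb,\gamma/2}N$. If $\theta:M\to N$ is linear, then Lemma \ref{SourceLem}, applied to the $k$th component of $\theta$, gives $\|\theta-\Pi\|\geq1-\eps_k/2$ for every $k\geq1$. Thus $\|\theta-\Pi\|\geq1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{TB}]
Theorem \ref{ChrThm} shows that (\ref{TB1}) implies (\ref{TB2}). To pass from (\ref{TB2}) to (\ref{TB3}), take $\eps=1/2$ and $\theta(x)=uxu^*$. Theorem \ref{TA} shows that (\ref{TB3}) implies (\ref{TB1}).
\end{proof}

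\begin{proof}[Proof of Theorem \ref{TC}]
Represent $N$ in standard form on $L^2(N)$. Then $M=N'$ is noninjective and is also in standard form, with $M'=N$. Apply Section \ref{Fock} to $M$ with $\eps=\eps_k$. Conjugating \eqref{Dual} by $W$ gives a near inclusion $Q_k\subseteq_{\cb,7\eps_k}B_k$, where
\[
Q_k=W(Q_0\otimes I)W^*,\qquad B_k=\B(\Fs\otimes\mathbb C^2)\vnotimes p'Np',
\]
and $\Fs$ and $p'\in N$ depend on $k$. By Proposition \ref{Commutants}, the algebras $\widetilde Q_k=Q_k\vnotimes\B(\ell^2)$ and $\widetilde B_k=B_k\vnotimes\B(\ell^2)$ satisfy $\widetilde Q_k\subseteq_{\cb,7\eps_k}\widetilde B_k$.

Let $\theta:\widetilde Q_k\to\widetilde B_k$ be linear with $c=\|\theta-\id\|<\infty$. We claim that $c\geq1-\eps_k/2$. For each $\nu$, compress $\theta$ to a map $\theta_\nu:Q_k\otimes\Mat_\nu\to B_k\otimes\Mat_\nu$, and consider
\[
x\mapsto\iint u^*\theta_\nu(uxv)v^*\,du\,dv,
\]
where both integrals are over the unitary group of $I\otimes\Mat_\nu$. This is an $\Mat_\nu$-bimodule map within $c$ of the identity. So it has the form $\theta^{(\nu)}\otimes\id_{\Mat_\nu}$ for some $\theta^{(\nu)}:Q_k\to B_k$. Any point-weak$^*$ cluster point $\theta^{(\infty)}$ of these maps has $\|\theta^{(\infty)}-\id\|_{\cb}\leq c$. Lemma \ref{TargetLem} proves the claim.

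Since $N$ is properly infinite, it is isomorphic to $\widetilde N=\B(\ell^2)\vnotimes N$, acting on $\ell^2\otimes L^2(N)$. Each $\Fs$ is separable. So there are mutually orthogonal projections $q_k\in\widetilde N$ such that $q_k\widetilde Nq_k$, acting on the range of $q_k$, is unitarily equivalent to $\widetilde B_k$. With these identifications, put
\[
Q=\mathbb C\Big(I-\sum_kq_k\Big)\oplus\bigoplus_k\widetilde Q_k.
\]
Then $Q\subseteq_{\cb,\gamma/2}\widetilde N$. If $\theta:Q\to\widetilde N$ is linear, apply the claim to the map $x\mapsto q_k\theta(x)q_k$ on $\widetilde Q_k$ and let $k\to\infty$. This gives $\|\theta-\id_Q\|\geq1$.
\end{proof}

Theorem \ref{TA} applies in particular to the free group factors and to the strongly Kadison--Kastler stable factors of \cite{CCSSWW}. It also gives the following characterization of nuclearity.

\begin{corollary}\label{Nuclear}
Let $A$ be a $C^*$-algebra.
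\begin{enumerate}[(i)]
\item\label{Nuc1} Suppose that $A$ is nuclear, $\Pi$ is a nondegenerate representation of $A$, and $N$ is a von Neumann algebra with $\Pi(A)\subset_\gamma N$ for some $\gamma<1/100$. Then there is a unitary $u$ with $u\Pi(A)u^*\subseteq N$ and $\|u-I\|\leq150\gamma$.
\item\label{Nuc2} Suppose that $A$ is not nuclear and $\gamma>0$. Then there are a faithful nondegenerate representation $\Pi$ of $A$ and a von Neumann algebra $N$ such that $\Pi(A)\subset_{\cb,\gamma}N$ and $\|\theta-\Pi\|\geq1$ for every linear map $\theta:A\to N$.
\end{enumerate}
\end{corollary}

\begin{proof}
Recall that $A$ is nuclear if and only if $A^{**}$ is injective \cite{CE,Co}. Part (\ref{Nuc1}) is Christensen's result: Kaplansky's density theorem and weak$^*$ compactness give $\Pi(A)''\subset_\gamma N$, so Theorem \ref{ChrThm} applies.

For (\ref{Nuc2}), apply Theorem \ref{TA} to $A^{**}$, and let $\Pi$ be the restriction to $A$ of the resulting normal representation. A bounded linear map $\theta:A\to N$ has a normal extension $A^{**}\to N$. Passing to normal extensions does not change the norm of $\theta-\Pi$, so this norm is at least $1$.
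\end{proof}

Following \cite{MV}, call a function $\phi:A\to N$ a \emph{$\delta$-$^*$-homomorphism} if it maps contractions to contractions and preserves sums, products, adjoints and multiplication by scalars of modulus at most $1$ to within $\delta$ on the unit ball. That every nonnuclear $A$ admits such functions far from all $^*$-homomorphisms is the result of \cite{Ulam}. We obtain the following sharp form.

\begin{corollary}\label{UlamCor}
Let $A$ be a nonnuclear $C^*$-algebra and let $\delta>0$. Then there are a von Neumann algebra $N\subseteq\B(\Hs)$ and a $\delta$-$^*$-homomorphism $\phi:A\to N$ which, uniformly on the unit ball, is within $\delta$ of a representation of $A$ on $\Hs$ and at distance at least $1-\delta$ from every linear map $A\to N$.
\end{corollary}

\begin{proof}
Apply Corollary \ref{Nuclear} (\ref{Nuc2}) with $\gamma=\delta/8$. For each $a\in A$, choose $y_a\in N$ with $\|\Pi(a)-y_a\|\leq\gamma\|a\|$, and put $\phi(a)=y_a/(1+\gamma)$. Then $\|\phi(a)\|\leq\|a\|$ and $\|\phi(a)-\Pi(a)\|\leq2\gamma\|a\|$. All the assertions follow from the triangle inequality.
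\end{proof}

The larger algebras built in Section \ref{Fock} contain $\B(\Ks)$ as a tensor factor, and our methods do not produce finite ones. For the similarity problem studied in \cite{PR}, the well behaved targets are exactly the direct sums of an injective algebra and a finite one. In view of Theorem \ref{TC}, the same classification for complete near inclusions comes down to the following question.

\begin{question}\label{FiniteQ}
Is every sufficiently small complete near inclusion into a finite von Neumann algebra implemented by a unitary close to the identity?
\end{question}

\begin{thebibliography}{99}

\bibitem{AFT} V.~Alekseev, I.~Farah and A.~Thom, \emph{Ulam stability for classes of nuclear $C^*$-algebras}, arXiv:2606.03757.

\bibitem{Bu} A.~Buchholz, \emph{Operator Khintchine inequality in non-commutative probability}, Math. Ann. \textbf{319} (2001), 1--16.

\bibitem{CCSSWW:PNAS} J.~Cameron, E.~Christensen, A.~M. Sinclair, R.~R. Smith, S.~White and A.~D. Wiggins, \emph{Type II$_1$ factors satisfying the spatial isomorphism conjecture}, Proc. Natl. Acad. Sci. USA \textbf{109} (2012), 20338--20343.

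\bibitem{CCSSWW} J.~Cameron, E.~Christensen, A.~M. Sinclair, R.~R. Smith, S.~White and A.~D. Wiggins, \emph{Kadison--Kastler stable factors}, Duke Math. J. \textbf{163} (2014), 2639--2686.

\bibitem{CE} M.-D. Choi and E.~G. Effros, \emph{Nuclear $C^*$-algebras and injectivity: the general case}, Indiana Univ. Math. J. \textbf{26} (1977), 443--446.

\bibitem{Chr} E.~Christensen, \emph{Near inclusions of $C^*$-algebras}, Acta Math. \textbf{144} (1980), 249--265.

\bibitem{CS} E.~Christensen and A.~M. Sinclair, \emph{On von Neumann algebras which are complemented subspaces of $B(H)$}, J. Funct. Anal. \textbf{122} (1994), 91--102.

\bibitem{Co} A.~Connes, \emph{Classification of injective factors}, Ann. of Math. (2) \textbf{104} (1976), 73--115.

\bibitem{DS} K.~R. Davidson and S.~J. Szarek, \emph{Local operator theory, random matrices and Banach spaces}, Handbook of the geometry of Banach spaces, Vol.~I, North-Holland, 2001, 317--366.

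\bibitem{Ha0} U.~Haagerup, \emph{The standard form of von Neumann algebras}, Math. Scand. \textbf{37} (1975), 271--283.

\bibitem{Ha} U.~Haagerup, \emph{Injectivity and decomposition of completely bounded maps}, Lecture Notes in Math. \textbf{1132}, Springer, 1985, 170--222.

\bibitem{HP} U.~Haagerup and G.~Pisier, \emph{Bounded linear operators between $C^*$-algebras}, Duke Math. J. \textbf{71} (1993), 889--925.

\bibitem{Ju} M.~Junge, \emph{Embedding of the operator space $OH$ and the logarithmic `little Grothendieck inequality'}, Invent. Math. \textbf{161} (2005), 225--286.

\bibitem{KK} R.~V. Kadison and D.~Kastler, \emph{Perturbations of von Neumann algebras. I. Stability of type}, Amer. J. Math. \textbf{94} (1972), 38--54.

\bibitem{KP} N.~J. Kalton and N.~T. Peck, \emph{Twisted sums of sequence spaces and the three space problem}, Trans. Amer. Math. Soc. \textbf{255} (1979), 1--30.

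\bibitem{MV} P.~McKenney and A.~Vignati, \emph{Ulam stability for some classes of $C^*$-algebras}, Proc. Roy. Soc. Edinburgh Sect. A \textbf{149} (2019), 45--59.

\bibitem{OAI1} OpenAI, \emph{Universal strong Kadison--Kastler stability}, preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem{OAI2} OpenAI, \emph{Near inclusions of von Neumann algebras without small spatial embeddings}, preprint, October 2026, \texttt{github.com/openai/math}.

\bibitem{Pa} V.~Paulsen, \emph{Completely bounded maps and operator algebras}, Cambridge University Press, 2002.

\bibitem{Pi} G.~Pisier, \emph{Projections from a von Neumann algebra onto a subalgebra}, Bull. Soc. Math. France \textbf{123} (1995), 139--153.

\bibitem{PR} G.~Pisier and J.~Roydor, \emph{Operator space theory from the maximal viewpoint}, arXiv:2610.21929.

\bibitem{Po} S.~Popa, \emph{Independence properties in subalgebras of ultraproduct II$_1$ factors}, J. Funct. Anal. \textbf{266} (2014), 5818--5846.

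\bibitem{Sh} D.~Shlyakhtenko, \emph{Free quasi-free states}, Pacific J. Math. \textbf{177} (1997), 329--368.

\bibitem{Ta} M.~Takesaki, \emph{Theory of operator algebras II}, Springer, 2003.

\bibitem{Ulam} \emph{Ulam stability characterizes nuclearity for $C^*$-algebras}, preprint, December 2026, arXiv:2612.17058.

\bibitem{Vo} D.~Voiculescu, \emph{Addition of certain non-commuting random variables}, J. Funct. Anal. \textbf{66} (1986), 323--346.

\end{thebibliography}

\end{document}
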